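\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{defin}[thm]{Definition}

\newcommand{\step}[1]{\par\medskip\noindent\textit{Step #1.}\ }

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\hN}{\frac12\mathbb Z^{\geq 0}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\vac}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Zhu}{\operatorname{Zhu}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Aut}{\operatorname{Aut}}
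\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\init}{\operatorname{in}}
\renewcommand{\subset}{\subseteq}

\begin{document}

\frenchspacing

\title{$\sW$-algebras and $C_1$-cofinite modules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The $C_1$-cofinite modules over a vertex operator algebra form a braided
monoidal category. It is a basic problem to decide when this category is
abelian and has duals. For affine $\sW$-algebras, the known cases rely on
detailed information about individual modules.

The main result of this paper is that $C_1$-cofiniteness passes to submodules
for every simple, self-dual vertex operator algebra that is freely generated by
finitely many fields. It follows from a form of the Artin--Rees lemma, which
holds although the associated graded ring is not Noetherian.

We also show that, for even nilpotent $f$, the contragredient of a simple
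$\sW^k(\fg,f)$-module is its twist by an automorphism. Together with a theorem
of McRae, this shows that at non-critical level the $C_1$-cofinite
$\sW^k(\fg,f)$-modules form a locally finite abelian ribbon category exactly
when $\sW^k(\fg,f)$ is simple. This includes all principal $\sW$-algebras at
all negative levels.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The subject of this paper is a finiteness question: is a submodule of a
$C_1$-cofinite module again $C_1$-cofinite? An affirmative answer is the first
thing one needs in order to treat the fusion of modules over a vertex algebra
by the methods of tensor categories.

We answer the question for simple, self-dual, freely generated vertex operator
algebras. The main examples are affine $\sW$-algebras, and for these we go on
to construct ribbon categories. The finiteness theorem itself uses no Lie
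theory, and a reader interested only in that theorem can stop after
\S \ref{s:ar}.

\subsection{Some notation}\label{ss:notation}

The ground field is $\bC$.

By a \emph{vertex operator algebra} we mean a purely even conformal vertex
algebra $V=\bigoplus_{n\in\hN}V_n$ with $\dim V_n<\infty$ and $V_0=\bC\vac$.
It is \emph{integral} if $V_n=0$ for $n\notin\bZ$. We write
$Y(a,z)=\sum_{j\in\bZ}a_{(j)}z^{-j-1}$ and $T=L_{-1}$.

We say that $V$ is \emph{non-degenerate} if it is simple and $L_1V_1=0$. For
integral $V$, this means that $V$ is simple and self-contragredient
\cite{li-form}.

We say that $V$ is \emph{freely generated} if there are finitely many vectors
$x^i\in V_{\Delta_i}$, with $\Delta_i>0$, such that the ordered monomials in
the modes $x^i_{(j)}$ with $j<0$, applied to $\vac$, form a basis of $V$.

A \emph{module} is always a grading-restricted generalized module. So it is the
direct sum of finite-dimensional generalized eigenspaces for $L_0$, and the
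eigenvalues in each coset of $\bZ$ are bounded below. For a module $M$, we set:
\[
C_1(M)=\operatorname{span}\{a_{(-1)}m \mid a\in V_n,\ n>0,\ m\in M\}.
\]
The module is \emph{$C_1$-cofinite} if $\dim M/C_1(M)<\infty$. We let
$\sC^1(V)$ denote the category of these modules. Since $M\mapsto M/C_1(M)$ is
right exact, $\sC^1(V)$ is closed under quotients and extensions.

\subsection{Fusion of $C_1$-cofinite modules}

This condition goes back to Nahm \cite{nahm}, and Miyamoto \cite{miyamoto}
showed that it is preserved by fusion. Huang \cite{huang} has proved that
$\sC^1(V)$ is a braided monoidal category for every integral $V$. His theorem
does not say that the category is abelian, or that its objects have duals.

What is known about these questions in general is conditional.

\begin{thm}\label{t:known}
Let $V$ be an integral vertex operator algebra, and suppose that $\sC^1(V)$ is
closed under contragredients.
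\begin{enumerate}
\item\label{i:hlz} \textup{(\cite{cjory}, \cite{cy}; see \cite{mcrae-deligne}
\S 3.)} $\sC^1(V)$ is a locally finite abelian category. It carries the braided
tensor structure of Huang--Lepowsky--Zhang, with a twist.
\item\label{i:mcrae} \textup{(McRae, \cite{mcrae-rigid} Theorem 4.4.)} If $V$
is non-degenerate, then $\sC^1(V)$ is rigid, and is a braided ribbon category.
\end{enumerate}
\end{thm}

Part \eqref{i:mcrae} extends a theorem of Etingof--Penneys \cite{ep} on
semisimple categories.

\subsection{}

The hypothesis of Theorem \ref{t:known} has been checked one family at a time.

For affine vertex algebras every simple module is $C_1$-cofinite, so only
finite length is at issue; see \cite{kl} and \cite{cy}. Once there are
generators of weight greater than $1$, simple modules need not be
$C_1$-cofinite, and one has to know which of them can be composition factors of
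objects of $\sC^1(V)$. For the Virasoro algebra this was done in \cite{cjory},
using the Feigin--Fuchs description of Verma modules. The singlet algebras
\cite{cmy} and the algebra $W(2,2)$ \cite{apry} have also been treated.

For $\sW$-algebras of higher rank, a good deal is known at irrational level
about the modules obtained by reduction from Weyl modules; see \cite{af} and
\cite{afo}. But $\sC^1(V)$ is defined without reference to these modules, and
at rational level it is in general not semisimple.

\subsection{Main results}

Our first theorem requires no classification of modules.

\begin{thm}\label{t:main}
Let $V$ be a non-degenerate, freely generated vertex operator algebra. Then
every submodule of a $C_1$-cofinite $V$-module is $C_1$-cofinite.

Moreover, $\sC^1(V)$ consists exactly of the modules of finite length whose
composition factors are $C_1$-cofinite. In particular, it is a locally finite
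abelian category.
\end{thm}

Now let $\fg$ be a simple Lie algebra, let $f\in\fg$ be nilpotent, and let
$k\neq-h^\vee$. Let $\sW^k(\fg,f)$ be the universal affine $\sW$-algebra
attached to the Dynkin grading. It is integral exactly when $f$ is even.

\begin{thm}\label{t:w}
Put $\sW=\sW^k(\fg,f)$.
\begin{enumerate}
\item\label{i:w-ab} If $\sW$ is simple, then the conclusions of Theorem
\ref{t:main} hold for $\sW$.
\item\label{i:w-dual} If $\sW$ is simple and $f$ is even, then $\sC^1(\sW)$ is
closed under contragredients.
\item\label{i:w-rigid} Let $f$ be even. Then $\sC^1(\sW)$ is a locally finite
braided ribbon category, closed under subquotients, if and only if $\sW$ is
simple.
\end{enumerate}
\end{thm}

\begin{example}
Let $f$ be principal. Then $\sW$ is simple whenever the affine vertex algebra
$V^k(\fg)$ is simple \cite{arakawa-rep}, and the latter holds for all $k$ with
$k+h^\vee\notin\bQ^{\geq0}$ \cite{gk}. So we obtain a ribbon category for every
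$\fg$ at every irrational level and at every negative rational value of
$k+h^\vee$.

For arbitrary $f$, the algebra $\sW$ is simple at generic level \cite{cl}.
\end{example}

\subsection{Where is the difficulty?}\label{ss:difficulty}

A $C_1$-cofinite module $M$ has a filtration for which $\gr M$ is finitely
generated over the polynomial ring:
\[
A=\bC[x^i_{(j)} \mid j<0].
\]
If $A$ were Noetherian, Theorem \ref{t:main} would follow by giving a submodule
the induced filtration. But $A$ has infinitely many variables, and the theorem
is false without the hypothesis of simplicity.

\begin{example}\label{e:counter}
Let $V$ be the vacuum module of the semidirect product of the Virasoro algebra
with an abelian ideal spanned by elements $W_n$, where
$[L_m,W_n]=(m-n)W_{m+n}$. It is freely generated by two fields of weight $2$,
and it is graded by the number of factors $W_n$.

The submodule $V^{\geq1}\subset V$ is generated by one vector. On its quotient
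$V^{\geq1}/V^{\geq2}$, the algebra $V$ acts through its Virasoro quotient
$\Vir$. The Hilbert series of this module is $q^2/(1-q)$ times that of $\Vir$.
By Lemma \ref{l:c1-fil} below it is not $C_1$-cofinite, so neither is
$V^{\geq1}$. But $V$ itself is $C_1$-cofinite.
\end{example}

\subsection{The method}

Let $N\subset M$ be a submodule. The proof compares two estimates of size.

The first is commutative algebra. Although $\gr N$ need not be finitely
generated, it has finitely generated submodules that miss very little of it:
the Hilbert series of the quotient is $O((1-q)^K)$ times that of $A$, with $K$
as large as we like.

The second uses non-degeneracy. It says that a vector $w\in N$ can be recovered
from the vectors $a_{(j)}w$, $j\geq-1$, as soon as $a$ ranges over more than
half of some $V_n$. This is an analogue of Bernstein's inequality for
$D$-modules, and the dimension count is in the spirit of Joseph's proof of that
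inequality (see \cite{coutinho} Chapter 9).

The first estimate allows us to place all of these vectors $a_{(j)}w$ in the
part of $N$ that is under control. The second then brings $w$ itself under
control. The outcome is an Artin--Rees lemma with a small linear error, Theorem
\ref{t:ar}, and this error is harmless for $C_1$-cofiniteness.

\subsection{What is not proved}

Free generation is essential to the argument of \S \ref{s:poly}. We do not know
whether Theorem \ref{t:main} holds for every strongly finitely generated
non-degenerate $V$. In particular, we do not treat proper simple quotients of
$\sW^k(\fg,f)$, or superalgebras.

Closure under contragredients is proved only for $\sW$-algebras with $f$ even.
Rigidity is then deduced from Theorem \ref{t:known} \eqref{i:mcrae}, which is
used nowhere else.

\subsection{Structure of the paper}

In \S \ref{s:fil} we set up the filtrations and the pairing on $V$. The
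estimates for polynomial rings are in \S \ref{s:poly}. The two are combined in
\S \ref{s:ar}, where Theorem \ref{t:main} is proved. The applications to
$\sW$-algebras are in \S \ref{s:w}.

\subsection{Conventions}\label{ss:conv}

Every module is a direct sum of modules whose $L_0$-eigenvalues lie in a single
coset of $\frac12\bZ$, and submodules respect this decomposition. A
$C_1$-cofinite module has finitely many non-zero summands of this kind, since
the lowest eigenspace of each one injects into $M/C_1(M)$.

In \S\S \ref{s:fil}--\ref{s:ar} we therefore assume that there is only one
summand. We write $M=\bigoplus_{d\in\hN}M_d$, where $d$ is the eigenvalue of
$L_0$ up to a fixed shift, and call $d$ the \emph{degree}. Subquotients of $M$
inherit this grading. For $a\in V_n$, the operator $a_{(j)}$ has degree
$n-j-1$.

For a graded vector space $X$ we put $H_X(q)=\sum_d\dim(X_d)\,q^d$, where
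$0<q<1$ is real.

\section{Filtrations and the pairing}\label{s:fil}

\subsection{}

In this section, $V$ is freely generated by vectors $x^i\in V_{\Delta_i}$.
Non-degeneracy is assumed from \S \ref{ss:pairing} on.

The filtrations below are those of Li \cite{li-fil}. We recall what we need
about them.

\subsection{Order}

We give every mode $x^i_{(j)}$ the \emph{order} $\Delta_i$, whatever the value
of $j$. The order of a monomial in these modes is the sum of the orders of its
factors.

For real $P$, let $F_PV$ be the span of the basis monomials of order at most
$P$. For $j<0$, the degree $\Delta_i-j-1$ of $x^i_{(j)}$ is at least its order.
Therefore:
\begin{equation}\label{eq:v-order}
V_n\subset F_nV.
\end{equation}

\begin{defin}
A \emph{filtration} on a module $N$ is an increasing family of graded subspaces
$F_pN$, $p\in\frac12\bZ$, such that $F_pN=0$ for $p<0$ and:
\[
x^i_{(j)}F_pN\subset F_{p+\Delta_i}N \qquad\text{for all } j\in\bZ.
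\]
It need not be exhaustive. For real $p$, the symbol $F_pN$ is defined by
rounding $p$ down to $\frac12\bZ$.
\end{defin}

\begin{example}\label{e:sigma}
Let $\Sigma\subset N$ be a finite set of homogeneous vectors, each with a label
$p_s\in\hN$. Let $F^\Sigma_pN$ be the span of the vectors $\mu\cdot s$, where
$s\in\Sigma$ and $\mu$ is a monomial in the modes $x^i_{(j)}$, $j\in\bZ$, with
$\ord\mu+p_s\leq p$. This is a filtration.
\end{example}

\subsection{}

We will use the iterate formula:
\begin{equation}\label{eq:iterate}
(a_{(r)}b)_{(l)}=\sum_{j\geq0}(-1)^j\binom rj
\Big(a_{(r-j)}b_{(l+j)}-(-1)^r\,b_{(r+l-j)}a_{(j)}\Big).
\end{equation}
By induction on the length of a monomial, it shows that every filtration
satisfies:
\begin{equation}\label{eq:compat}
a_{(j)}F_pN\subset F_{p+P}N\qquad\text{for } a\in F_PV,\ j\in\bZ.
\end{equation}

The commutator of a mode of $x^i$ and a mode of $x^l$ is a linear combination
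of modes of the vectors $x^i_{(j)}x^l$, $j\geq0$. These lie in
$F_{\Delta_i+\Delta_l-1}V$ by \eqref{eq:v-order}. So the modes of the
generators commute on:
\[
\gr N=\bigoplus_p F_pN/F_{p-\frac12}N.
\]
Thus $\gr N$ is a module over the polynomial ring
$\widetilde A=\bC[x^i_{(j)}\mid j\in\bZ]$, and over its subring
$A=\bC[x^i_{(j)}\mid j<0]$. Everything is bigraded, by degree and order. For
the filtration $F^\Sigma$, the symbols of the elements of $\Sigma$ generate
$\gr N$ over $\widetilde A$.

By free generation, we have:
\[
H_V(q)=H_A(q)=\prod_i\prod_{n\geq0}(1-q^{\Delta_i+n})^{-1}.
\]

\subsection{$C_1$-cofiniteness in terms of order}

The next two lemmas say that a module is $C_1$-cofinite exactly when its
vectors have order not much larger than their degree.

\begin{lem}\label{l:c1-fil}
A $C_1$-cofinite module $M$ has a filtration such that $M_d\subset F_dM$ for
all $d$, and such that $\gr M$ is generated over $A$ by $\dim M/C_1(M)$
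bihomogeneous elements. In particular:
\[
H_M(q)\leq\dim(M/C_1(M))\cdot H_V(q).
\]
\end{lem}

\begin{proof}
Let $S$ be a homogeneous basis of a complement to $C_1(M)$. Label $s\in S$ by
$p_s=\deg s$, and take $F=F^S$.

A vector of degree $d$ is a linear combination of elements of $S$ of degree $d$
and of vectors $a_{(-1)}m$ with $a\in V_n$, $n>0$ and $m\in M_{d-n}$. By
\eqref{eq:v-order}, \eqref{eq:compat} and induction on $d$, it lies in $F_dM$.

For $j\geq0$ and $s\in S$, the vector $x^i_{(j)}s$ has degree at most
$p_s+\Delta_i-1$. So it lies in $F_{p_s+\Delta_i-1}M$, which means that
$x^i_{(j)}$ kills the symbol of $s$. Therefore these symbols generate $\gr M$
over $A$.
\end{proof}

\begin{lem}\label{l:criterion}
Let $0<\eps\leq\min_i\Delta_i^{-1}$. Suppose that a module $N$ contains a
finite labelled set $\Sigma$ such that:
\[
N_d\subset F^\Sigma_{(1+\eps)d}N\qquad\text{for all } d.
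\]
Then $N$ is $C_1$-cofinite.
\end{lem}

\begin{proof}
The filtration $F^\Sigma$ is exhaustive. Let $y=x^i_{(j)}$ with $j\geq0$, and
let $s\in\Sigma$. The vector $y^rs$ has degree at most $\deg s+r(\Delta_i-1)$.
Since $(1+\eps)(\Delta_i-1)\leq\Delta_i-\eps$, the hypothesis gives:
\[
y^rs\in F^\Sigma_{(1+\eps)\deg s+r\Delta_i-r\eps}N.
\]
For large $r$, this index is less than $p_s+r\Delta_i$. So $y$ acts nilpotently
on the symbol of $s$.

All but finitely many modes $y$ of this form kill $\Sigma$, for reasons of
degree. It follows that $\gr N$ is finitely generated over $A$.

Let $U\subset N$ be spanned by lifts of finitely many bihomogeneous generators.
By induction on $p$, each $F^\Sigma_pN$ lies in:
\[
U+\sum_{i}\sum_{j<0}x^i_{(j)}N.
\]
Finally, $x^i_{(-n-1)}=\frac1{n!}(T^nx^i)_{(-1)}$ for $n\geq0$. So
$N=U+C_1(N)$.
\end{proof}

\subsection{The pairing}\label{ss:pairing}

From now on $V$ is non-degenerate. For $a\in V_m$ and $b\in V_n$ with
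$m+n\in\bZ$, define $B(a,b)\in\bC$ by:
\[
a_{(m+n-1)}b=B(a,b)\cdot\vac.
\]
This is a variant of the invariant form of \cite{fhl} and \cite{li-form}.

\begin{lem}\label{l:nondeg}
The restriction of $B$ to $V_n\times V_n$ is non-degenerate for every $n$.
\end{lem}

\begin{proof}
This is clear for $n=0$. Since $L_1V_1=0$, the space $\bigoplus_{n>0}V_n$ is a
module over $\operatorname{span}(L_{-1},L_0,L_1)$ with positive $L_0$-weights.
Hence for $n>0$ we have:
\[
V_n=\bigoplus_{0\leq i<n}T^iQ_{n-i},\qquad Q_m=\ker(L_1|_{V_m}).
\]

For $a\in V_m$ and $b\in V_n$, the identities
$(Ta)_{(j)}=[T,a_{(j)}]=-j\,a_{(j-1)}$ give:
\[
B(a,Tb)=-B(Ta,b)=(m+n)B(a,b).
\]
For $a\in Q_m$ and $b\in Q_n$, the identity
$[L_1,a_{(j)}]=(2m-2-j)\,a_{(j+1)}$ gives:
\[
(m-n)B(a,b)\cdot\vac=L_1a_{(m+n-2)}b\in L_1V_1=0.
\]
So $B|_{V_n\times V_n}$ is block diagonal, and each block is a non-zero
multiple of $B|_{Q_m\times Q_m}$ for some $m>0$.

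Now let $0\neq b\in Q_m$. The vectors $a_{(j)}b$, for $a\in V$ and $j\in\bZ$,
span a submodule of $V$ (\cite{ll} Proposition 4.5.6). By simplicity they span
$V$. So $B(a,b)\neq0$ for some homogeneous $a$, necessarily of positive weight.
By the formulas above, we may take $a\in Q_m$.
\end{proof}

\subsection{}

Here is the way in which the pairing will be used.

\begin{lem}\label{l:half}
Let $E\subset V_n$ be a subspace with $\dim E>\frac12\dim V_n$, and let $w$ be
a vector in a module. Then $w$ lies in the span of the vectors:
\[
a_{(i)}b_{(j)}w\qquad(a,b\in E,\ i\in\bZ,\ j\geq-1).
\]
\end{lem}

\begin{proof}
By Lemma \ref{l:nondeg}, there are $a,b\in E$ with $a_{(2n-1)}b=\vac$. Apply
\eqref{eq:iterate} to $w$, with $r=2n-1$ and $l=-1$.
\end{proof}

\section{Two estimates for polynomial rings}\label{s:poly}

\subsection{}

This section concerns only the ring $A$. Hilbert series are taken with respect
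to degree.

\subsection{Approximation by finitely generated submodules}

The following is our substitute for the Hilbert basis theorem.

\begin{prop}\label{p:approx}
Let $X$ be a finitely generated graded $A$-module, let $I\subset X$ be a graded
submodule, and let $K\geq0$ be an integer. Then there is a finitely generated
graded submodule $I_0\subset I$ and a constant $C$ such that:
\[
H_{I/I_0}(q)\leq C(1-q)^KH_A(q)\qquad(0<q<1).
\]
\end{prop}

Here degrees in $X$ lie in $\hN$, as in \S \ref{ss:conv}.

\begin{proof}
\step{1}
We first treat monomial ideals. Let $R\subset A$ be the polynomial ring on any
subset of the variables, and let $J\subset R$ be a monomial ideal. We claim
that there is a finitely generated monomial ideal $J_0\subset J$ with:
\[
H_{J/J_0}(q)\leq C(1-q)^KH_R(q).
\]

We use induction on $K$, for all $R$ and $J$ at once. If $K=0$ or $J=0$, we
take $J_0=0$. Otherwise, choose a monomial $\mu=\prod_yy^{c_y}\in J$.

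There are finitely many pairs $(y,c)$, where $y$ is a variable and
$0\leq c<c_y$. For each of them, let $R_y\subset R$ be the polynomial ring on
the variables other than $y$, and put:
\[
J^{y,c}=\{\nu\in R_y\mid y^c\nu\in J\}.
\]
This is a monomial ideal of $R_y$. Choose $J_0^{y,c}\subset J^{y,c}$ by the
inductive hypothesis for $K-1$. Let $J_0\subset J$ be generated by $\mu$ and by
the sets $y^cJ^{y,c}_0$.

A monomial in $J\setminus J_0$ is not divisible by $\mu$. So it has the form
$y^c\nu$, for one of our pairs $(y,c)$ and some monomial
$\nu\in J^{y,c}\setminus J^{y,c}_0$. Therefore:
\[
H_{J/J_0}(q)\leq\sum_{(y,c)}H_{J^{y,c}/J_0^{y,c}}(q)
\leq C'(1-q)^{K-1}\sum_{(y,c)}H_{R_y}(q).
\]
Since $H_{R_y}(q)=(1-q^{\deg y})H_R(q)$, the claim follows.

\step{2}
In general, we may replace $X$ by a finite free module
$\bigoplus_sA\cdot\xi_s$ mapping onto it, and $I$ by its preimage.

Order the monomials $\mu\cdot\xi_s$ first by $s$, and then lexicographically in
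$\mu$. This order is compatible with multiplication. So the initial terms of
homogeneous elements of $I$ span a submodule:
\[
\init(I)=\bigoplus_sJ_s\cdot\xi_s
\]
where each $J_s$ is a monomial ideal. It has the same Hilbert series as $I$,
because the graded pieces are finite-dimensional.

Choose $J_{s,0}\subset J_s$ by Step 1. For each of the finitely many monomial
generators of $\bigoplus_sJ_{s,0}\cdot\xi_s$, choose a homogeneous element of
$I$ with that initial term. Let $I_0$ be generated by these elements. Then
$\init(I_0)$ contains $\bigoplus_sJ_{s,0}\cdot\xi_s$, so:
\[
H_{I/I_0}(q)\leq\sum_sH_{J_s/J_{s,0}}(q). \qedhere
\]
\end{proof}

\begin{rem}\label{r:bigraded}
If $X$ and $I$ are bigraded, we may replace the generators of $I_0$ by their
bihomogeneous components, since this only enlarges $I_0$.
\end{rem}

\subsection{Most monomials have small order}

For $P>0$, put:
\[
H_{>P}(q)=\sum_{\ord\mu>P}q^{\deg\mu}
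\]
where the sum is over monomials $\mu\in A$. Let $c_i=\lceil\Delta_i/2\rceil$
and $\kappa=\sum_ic_i$.

\begin{lem}\label{l:tail}
For $q=e^{-t}$ with $t>0$, we have:
\[
H_{>P}(q)\leq e^{-tP/2}\,(1-e^{-t/4})^{-\kappa}\,H_A(q).
\]
\end{lem}

\begin{proof}
We have:
\[
H_{>P}(q)\leq e^{-tP/2}\sum_\mu e^{-t(\deg\mu-\frac12\ord\mu)}
=e^{-tP/2}\prod_i\prod_{n\geq0}\big(1-e^{-t(\Delta_i/2+n)}\big)^{-1}.
\]
For $n\geq c_i$, we have $\Delta_i/2+n\geq\Delta_i+(n-c_i)$. So the product of
the factors with $n\geq c_i$ is at most $H_A(q)$. There are $\kappa$ other
factors. Each is at most $(1-e^{-t/4})^{-1}$, because $\Delta_i\geq\frac12$.
\end{proof}

\section{The Artin--Rees theorem}\label{s:ar}

\subsection{}

In this section, $V$ is non-degenerate and freely generated. We prove the
following result, and deduce Theorem \ref{t:main} from it.

\begin{thm}\label{t:ar}
Let $M$ be a module with an exhaustive filtration such that $\gr M$ is finitely
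generated over $A$. Let $N\subset M$ be a submodule, and let $\eps>0$. Then
there is a finite labelled set $\Sigma\subset N$ such that:
\[
N_d\cap F_pM\subset F^\Sigma_{p+\eps d}N\qquad\text{for all } p \text{ and } d.
\]
\end{thm}

\begin{rem}
We do not assume that $N$ is finitely generated.
\end{rem}

\subsection{}

We will twice use the following inequality, valid for any $\hN$-graded space
$X$ and any $d\in\hN$:
\begin{equation}\label{eq:sum}
\sum_{n\in\hN}q^n\sum_{m\leq n+d}\dim X_m
\ \leq\ \frac{q^{-d}}{1-q^{1/2}}\,H_X(q).
\end{equation}
It is obtained by summing first over $n\geq m-d$.

\begin{proof}[Proof of Theorem \ref{t:ar}]
Put $F_pN=N\cap F_pM$, so that $\gr N$ is a bigraded $A$-submodule of $\gr M$.
With $\kappa$ as in Lemma \ref{l:tail}, put:
\[
\lambda=\frac{4(\kappa+1)}{\eps}
\]
and fix an integer $K>\lambda+1$.

\step{1}
We construct $\Sigma$, together with a large subspace of $N$ on which the
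filtrations $F$ and $F^\Sigma$ agree.

By Proposition \ref{p:approx} and Remark \ref{r:bigraded}, there is a submodule
$I_0\subset\gr N$, generated by finitely many bihomogeneous elements, with:
\[
H_{\gr N/I_0}(q)\leq C(1-q)^KH_V(q).
\]
Lift each generator to a homogeneous vector $s\in F_{p_s}N$, where $p_s$ is the
order of that generator. Let $\Sigma$ be the set of these lifts, with labels
$p_s$.

Choose a basis of $I_0$ consisting of elements $\mu\cdot\bar s$, where
$\mu\in A$ is a monomial and $\bar s$ is the symbol of $s\in\Sigma$. Lift each
of them to the vector $\mu\cdot s\in F^\Sigma_{\ord\mu+p_s}N$, with the factors
of $\mu$ written in any order. Let $G\subset N$ be the span of these vectors.
It is a graded subspace, and:
\begin{equation}\label{eq:g-large}
H_{N/G}(q)=H_{\gr N/I_0}(q)\leq C(1-q)^KH_V(q).
\end{equation}

The symbols of our spanning vectors are linearly independent. So a linear
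combination of them lies in $F_pN$ only if every vector that occurs in it has
$\ord\mu+p_s\leq p$. Therefore:
\begin{equation}\label{eq:g-good}
G\cap F_pN\subset F^\Sigma_pN\qquad\text{for all } p.
\end{equation}

\step{2}
Let $w\in N_d\cap F_pN$ with $d>0$, and put $P=\eps d/2$. For $n\in\hN$,
define:
\[
E_n=\{b\in V_n\cap F_PV\mid b_{(j)}w\in G\text{ for all } j\geq-1\}.
\]
We claim that $w\in F^\Sigma_{p+\eps d}N$, provided that
$\dim E_n>\frac12\dim V_n$ for some $n$.

Indeed, let $a,b\in E_n$ and $j\geq-1$. By \eqref{eq:compat} and
\eqref{eq:g-good}, we have:
\[
b_{(j)}w\in G\cap F_{p+P}N\subset F^\Sigma_{p+P}N.
\]
Applying \eqref{eq:compat} to the filtration $F^\Sigma$ gives
$a_{(i)}b_{(j)}w\in F^\Sigma_{p+2P}N$ for every $i$. The claim now follows from
Lemma \ref{l:half}.

\step{3}
We show that such an $n$ exists as soon as $d$ exceeds a bound $d_0$ that is
independent of $w$ and $p$.

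For $b\in V_n$, the vectors $b_{(j)}w$ with $j\geq-1$ have distinct degrees,
all at most $n+d$. So $E_n$ is the kernel of a linear map:
\[
V_n\cap F_PV\to\bigoplus_{m\leq n+d}(N/G)_m.
\]
Suppose that $\dim E_n\leq\frac12\dim V_n$ for every $n$. Then:
\[
\tfrac12\dim V_n\leq\dim\big(V_n/(V_n\cap F_PV)\big)+\sum_{m\leq n+d}\dim(N/G)_m.
\]
Multiply by $q^n$, where $q=e^{-t}$, and sum over $n$. Using Lemma
\ref{l:tail}, \eqref{eq:sum} and \eqref{eq:g-large}, and dividing by $H_V(q)$,
we obtain:
\begin{equation}\label{eq:contra}
\tfrac12\leq C_0\big(t^{-\kappa}e^{-t\eps d/4}+t^{K-1}e^{td}\big)
\qquad(0<t\leq1).
\end{equation}
Here $C_0$ depends only on $\kappa$ and $C$.

Now take:
\[
t=\frac{\lambda\log d}{d}.
\]
For large $d$ we have $d^{-1}\leq t\leq1$. The two terms in \eqref{eq:contra}
then satisfy:
\[
t^{-\kappa}e^{-t\eps d/4}\leq d^{\kappa}\cdot d^{-\kappa-1},\qquad
t^{K-1}e^{td}=(\lambda\log d)^{K-1}\,d^{\lambda+1-K}.
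\]
Both tend to $0$ as $d\to\infty$. This contradicts \eqref{eq:contra} for all
$d$ larger than some $d_0$.

\step{4}
The desired inclusion is now proved for $d>d_0$. For each $d\leq d_0$, choose a
basis of $N_d$ adapted to the filtration $F$, and add its elements to $\Sigma$,
labelled by their orders in $F$. This only enlarges $F^\Sigma$, and the
inclusion then holds for every $d$.
\end{proof}

\subsection{Lengths}

To complete the proof of Theorem \ref{t:main}, we need one more consequence of
Lemma \ref{l:half}. Tensor powers are used for a related character bound in
\cite{zhu-c2} \S 7.

\begin{lem}\label{l:length}
Let $X$ be a module with $X_d\neq0$. Then $H_X(q)\geq q^dH_V(q)$.
\end{lem}

\begin{proof}
Choose $0\neq w\in X_d$. By Lemma \ref{l:half}, the space of $b\in V_n$ with
$b_{(j)}w=0$ for all $j\geq-1$ has dimension at most $\frac12\dim V_n$. So
$\sum_{m\leq n+d}\dim X_m\geq\frac12\dim V_n$. By \eqref{eq:sum}:
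\[
H_X(q)\geq\tfrac12(1-q^{1/2})\,q^dH_V(q).
\]

The algebra $V^{\otimes r}$ is freely generated, it is simple (\cite{fhl}
\S 4.7), and $L_1$ kills its weight $1$ space. So the same inequality holds for
the $V^{\otimes r}$-module $X^{\otimes r}$:
\[
H_X(q)^r\geq\tfrac12(1-q^{1/2})\,q^{rd}H_V(q)^r.
\]
Take $r$th roots and let $r\to\infty$.
\end{proof}

\subsection{}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $M$ be $C_1$-cofinite. We may assume that it is graded as in
\S \ref{ss:conv}. Filter it as in Lemma \ref{l:c1-fil}.

Let $N\subset M$ be a submodule, and apply Theorem \ref{t:ar} with
$\eps=\min_i\Delta_i^{-1}$. Since $N_d\subset F_dM$, we obtain
$N_d\subset F^\Sigma_{(1+\eps)d}N$ for all $d$. By Lemma \ref{l:criterion}, $N$
is $C_1$-cofinite. Hence so is every subquotient of $M$.

Suppose that $M$ has a chain of submodules with $r$ non-zero successive
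quotients. By Lemmas \ref{l:length} and \ref{l:c1-fil}, there are
$d_1,\ldots,d_r$ with:
\[
(q^{d_1}+\cdots+q^{d_r})H_V(q)\leq H_M(q)\leq\dim(M/C_1(M))\cdot H_V(q).
\]
Letting $q\to1$ shows that $r$ is bounded. So $M$ has finite length.

Conversely, a module of finite length with $C_1$-cofinite composition factors
is $C_1$-cofinite, since $\sC^1(V)$ is closed under extensions. Finally,
morphism spaces in $\sC^1(V)$ are finite-dimensional, because its objects are
finitely generated and have finite-dimensional graded pieces.
\end{proof}

\section{Applications to $\sW$-algebras}\label{s:w}

\subsection{}

Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in the simple Lie algebra $\fg$, and
a level $k\neq-h^\vee$. Let $\fg=\bigoplus_j\fg_j$ be the grading by
eigenvalues of $\operatorname{ad}(h/2)$, and put $\sW=\sW^k(\fg,f)$.

By \cite{kw} Theorem 4.1, $\sW$ is a freely generated vertex operator algebra
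in the sense of \S \ref{ss:notation}. It has $\dim(\fg^f\cap\fg_{-j})$
generators of weight $1+j$ for each $j\geq0$. Because we use the Dynkin
grading, we have $L_1\sW_1=0$; see \cite{kw} Theorem 2.1 and \cite{ave} \S 6.

So $\sW$ is non-degenerate whenever it is simple, and Theorem \ref{t:w}
\eqref{i:w-ab} is a case of Theorem \ref{t:main}.

\subsection{Contragredients}

From now on $f$ is even. The purpose of the next subsections is to prove the
following, in which $\sW$ need not be simple.

\begin{prop}\label{p:dual}
Let $X$ be a simple $\sW$-module. Then its contragredient $X'$ is isomorphic to
the twist of $X$ by an automorphism of the vertex operator algebra $\sW$.
\end{prop}

The idea is to compare the corresponding primitive ideals in $U(\fg)$, where
the analogous statement follows from Duflo's theorem.

\subsection{Recollections on Zhu algebras}\label{ss:zhu}

For an integral vertex operator algebra $V$, a simple module $X$ is determined
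by its lowest weight space. This is a finite-dimensional simple module over
$\Zhu(V)$ \cite{zhu}, so it is determined in turn by its annihilator
$I(X)\subset\Zhu(V)$.

The operator:
\[
\phi=e^{L_1}(-1)^{L_0}
\]
induces an anti-involution of $\Zhu(V)$, and $I(X')=\phi(I(X))$ by the
definition of the contragredient.

The operator $\phi$ implements the change of sign of the coordinate on the
cylinder. It induces an anti-involution of the Zhu algebra in the same way for
any $\bZ$-graded conformal vertex superalgebra on which $L_1$ is locally
nilpotent.

\subsection{Recollections on finite $\sW$-algebras}\label{ss:finite-w}

Recall that $\sW$ is the zeroth cohomology of a complex
$V^k(\fg)\otimes\Lambda$, where $\Lambda$ is the fermionic ghost system of
$\fg_{>0}$. Its conformal vector is the class of the cocycle:
\begin{equation}\label{eq:conformal}
\big(L^{\mathrm{Sug}}+\tfrac12Th\big)\otimes\vac+\vac\otimes L^\Lambda.
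\end{equation}
For this conformal vector, a current $u\in\fg_j$ has weight $1-j$.

Let $\widetilde Z\subset\Aut(\fg)$ be the stabilizer of $(e,h,f)$, and let
$Z\subset\widetilde Z$ be the subgroup of inner automorphisms. The group
$\widetilde Z$ acts on the complex and fixes \eqref{eq:conformal}. So it acts
on $\sW$ by automorphisms of vertex operator algebras.

We need two results.

\begin{itemize}
\item (\cite{dsk}; \cite{arakawa-rat} Theorem 8.1.) The Zhu algebra of
$V^k(\fg)\otimes\Lambda$ is the tensor product $U(\fg)\otimes\Cl$ of the Zhu
algebras of the two factors, where $\Cl$ is a Clifford algebra. A current
$u\in\fg$ maps to $u$ plus a scalar. With the induced differential, the natural
map:
\[
\Zhu(\sW)\to H^0(U(\fg)\otimes\Cl)=U(\fg,f)
\]
to the finite $\sW$-algebra is an isomorphism.

\item (Losev, \cite{losev} Theorem 1.2.2.) For a two-sided ideal
$J\subset U(\fg)$, let $J_\dagger\subset U(\fg,f)$ be the image of
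$H^0(J\otimes\Cl)$. Let $I\subset U(\fg,f)$ be a primitive ideal of finite
codimension. Then there is a largest $J$ with $J_\dagger\subset I$. It is
denoted by $I^\dagger$, and it is primitive. Two such ideals $I_1$ and $I_2$
have $I_1^\dagger=I_2^\dagger$ only if they are conjugate under
$Z$.\footnote{The agreement of this description of $J_\dagger$ with Losev's
goes through Ginzburg's reduction functor \cite{ginzburg}; see \cite{losev}
\S 3.5 and \cite{arakawa-rat} \S\S 2--3. The ideal $I^\dagger$ is the
annihilator of the simple Whittaker module that corresponds to $I$ under
Skryabin's equivalence.}
\end{itemize}

\subsection{}

We now combine these facts.

\begin{proof}[Proof of Proposition \ref{p:dual}]
Put $I=I(X)$. Let $S$ be the antipode of $U(\fg)$.

\step{1}
We claim that $\phi(I)^\dagger=S(I^\dagger)$.

Form the operator $\phi$ on $V^k(\fg)\otimes\Lambda$ using
\eqref{eq:conformal}. Here $L_1$ is locally nilpotent, because on each factor
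it lowers the usual non-negative grading. The operator $\phi$ commutes with the
differential, and it induces the operator $\phi$ on $\sW$. By the form of
\eqref{eq:conformal}, it acts on $U(\fg)\otimes\Cl$ as a tensor product
$\phi_1\otimes\phi_2$. Therefore:
\[
\phi(J_\dagger)=\phi_1(J)_\dagger
\]
for every ideal $J$.

The anti-automorphism $\phi_1$ sends $u\in\fg_j$ to $(-1)^{1-j}u$ plus a
scalar. These scalars vanish, because $\fg=[\fg,\fg]$. So $\phi_1$ is the
composition of $S$ with the inner automorphism
$\exp(\pi\sqrt{-1}\operatorname{ad}(h/2))$. Inner automorphisms preserve all
two-sided ideals, so $\phi_1(J)=S(J)$. The claim now follows from the
description of $I^\dagger$ as a largest ideal.

\step{2}
Next, we find $\theta\in\widetilde Z$ such that $\theta(J)=S(J)$ for every
primitive ideal $J\subset U(\fg)$.

Let $\omega$ be a Chevalley involution that acts by $-1$ on a Cartan subalgebra
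containing $h$. The anti-involution $S\omega$ preserves the annihilator of
every simple highest weight module, because such a module has a non-degenerate
contravariant form. By Duflo's theorem \cite{duflo}, every primitive ideal is
such an annihilator. So $\omega(J)=S(J)$ for primitive $J$.

The triple $\omega(e,h,f)$ has semisimple element $-h$, which is conjugate to
$h$. Triples with conjugate semisimple elements are conjugate (\cite{cm}
\S 3.4). So we may compose $\omega$ with an inner automorphism to obtain
$\theta\in\widetilde Z$.

\step{3}
By the first two steps:
\[
\theta(I)^\dagger=\theta(I^\dagger)=S(I^\dagger)=\phi(I)^\dagger.
\]
By Losev's theorem, $I(X')=\phi(I)=g\theta(I)$ for some $g\in Z$. By
\S \ref{ss:zhu}, this means that $X'$ is the twist of $X$ by the automorphism
$g\theta$ of $\sW$.
\end{proof}

\begin{rem}
For principal $f$, the algebra $U(\fg,f)$ is the center of $U(\fg)$, and
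Losev's theorem is not needed. In this case the contragredients of the simple
modules were determined in \cite{arakawa-rep}.
\end{rem}

\subsection{Ribbon structure}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{t:w} \eqref{i:w-dual} and \eqref{i:w-rigid}]
Suppose that $\sW$ is simple, and let $M\in\sC^1(\sW)$. By Theorem
\ref{t:main}, $M$ has finite length, and its composition factors
$X_1,\ldots,X_r$ are $C_1$-cofinite.

Twisting by an automorphism does not change the subspace $C_1(X_i)$. So each
$X_i'$ is $C_1$-cofinite, by Proposition \ref{p:dual}. These are the
composition factors of $M'$, so $M'\in\sC^1(\sW)$. This proves
\eqref{i:w-dual}.

Theorem \ref{t:known} now applies, and shows that $\sC^1(\sW)$ is a braided
ribbon category. It is locally finite and closed under subquotients by Theorem
\ref{t:main}.

Conversely, suppose that $\sC^1(\sW)$ has these properties. Its unit object is
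$\sW$, whose endomorphism algebra is $\bC$. The unit of a locally finite rigid
abelian monoidal category is semisimple (\cite{egno} Theorem 4.3.8), so $\sW$
is a simple object. Since $\sC^1(\sW)$ is closed under submodules, $\sW$ is a
simple vertex algebra.
\end{proof}

\end{document}
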